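\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Pp}{\mathscr P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Zeta functions on moduli spaces]{Heat expansions and unusual poles of
$\zeta$-functions on the moduli spaces of Riemann surfaces}
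\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the heat trace of the Weil--Petersson Laplacian on the moduli
space $\M_{g,n}$ has a complete small-time expansion, for all $g$ and $n$ and on
forms of every bidegree. The associated $\zeta$-functions therefore extend
meromorphically to the whole plane, and regularized determinants and holomorphic
torsion can be defined on $\M_{g,n}$. The poles lie in an arithmetic progression
of step $\frac16$. The second pole always occurs at an unusual location, and its
residue is an explicit multiple of a weighted volume of the Deligne--Mumford
boundary. The proof treats crossings of arbitrarily many boundary divisors, as
well as the orbifold points.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we establish the meromorphic continuation of the spectral
$\zeta$-functions of the moduli space $\M_{g,n}$ of Riemann surfaces with its
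Weil--Petersson metric. Recall that on a closed manifold of dimension $2m$ the
$\zeta$-function of a Laplacian is meromorphic, with at most simple poles at
$m,m-1,\dots,1$. Kirsten, Loya and Park \cite{KLP} showed that this picture
breaks down on conic manifolds, where there can be poles at unusual locations
and countably many logarithmic branch points. These effects are produced by the
choice of a self-adjoint extension, and they disappear for the Friedrichs
extension. One would like to know what happens on singular spaces that come with
a canonical Laplacian. Moduli space is a basic example, and it lies outside the
conic theory: its singularities are cusps, and these cusps cross one another.
With $m=3g-3+n\ge1$, we prove the following.
\begin{enumerate}[\it (1)]
\item The Hodge--de Rham operator of $\M_{g,n}$ is essentially self-adjoint and
has discrete spectrum.
\item In every bidegree the heat trace has a \emph{complete} expansion in powers
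of $t^{1/6}$ and $\log t$. The $\zeta$-function is meromorphic on all of $\C$;
in particular it has no branch points.
\item There is always a pole at the unusual location $s=m-\frac23$. Its residue
measures the Weil--Petersson volume of the boundary.
\end{enumerate}

\subsection{A simple example}\label{ss:simple}
The space $\M_{0,4}$ is a sphere with three punctures and has area $\pi^2$. Near
each puncture the metric is asymptotic to the horn
$d\hat r^2+(\hat r^3/8\pi^3)^2d\theta^2$. At time $t$ the heat kernel notices
that the circles $\hat r=\mathrm{const}$ close up as soon as their length is at
most of order $\sqrt t$, that is, for $\hat r\lesssim t^{1/6}$. This region has
area of order $t^{2/3}$. Accordingly, Theorem \ref{t:heat} gives on functions
\[
\Tr e^{-t\Delta}=\frac{\pi}{4t}
+\frac{\Gamma(\frac23)\,\zeta_R(\frac43)}{\pi^{1/3}}\;t^{-1/3}+o(t^{-1/3}),
\]
where $\zeta_R$ is the Riemann zeta function. So $\zeta(s,\Delta)$ has a pole at
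$s=\frac13$.

\subsection{Operators on moduli spaces}
Write $\M=\M_{g,n}$. We regard $\M$ and its Deligne--Mumford compactification
$\Mb$ as effective orbifolds. The boundary $\Mb\setminus\M$ is a divisor with
normal crossings. Where $k$ of its branches meet there are coordinates in which
the Weil--Petersson metric behaves like
\begin{equation}\label{e:rough}
\pi^3\sum_{j=1}^k\big(4\,dr_j^2+r_j^6\,d\theta_j^2\big)+g_{\mathrm{stratum}} .
\end{equation}
This also fixes our normalization: the K\"ahler form is one half of the sum of
the forms $d(\text{length})\wedge d(\text{twist})$. Let $D=d+d^*$ act on
compactly supported smooth forms on $\M$. We show in Proposition \ref{p:esa}
that $D$ is essentially self-adjoint. So $\Delta=D^2$ is the Friedrichs extension
of the Hodge Laplacian, and by the K\"ahler identities it preserves bidegree. We
write $\Delta_{p,q}$ for its restriction to $(p,q)$-forms, and
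\[
\zeta(s,\Delta_{p,q})=\sum_{\mu\ne0}\mu^{-s},
\]
where $\mu$ runs over the eigenvalues, counted with multiplicity.

The behavior \eqref{e:rough} goes back to Masur \cite{Mas}; see also
\cite{Wo,Ya}. A complete expansion of the metric was obtained by Mazzeo and
Swoboda \cite{MS} along the smooth part of the boundary, and by Melrose and Zhu
\cite{MZ} everywhere. Saper \cite{Sap} computed the $L^2$-cohomology. The
spectral theory of $\M$ was begun by Ji, Mazzeo, M\"uller and Vasy \cite{JMMV},
who proved essential self-adjointness, discreteness and Weyl's law for the
Laplacian on functions. Isolated horns were studied by Lesch and Peyerimhoff
\cite{LP}. Gell-Redman and Swoboda \cite{GS} constructed the heat kernel on forms
for cusp edges along a smooth stratum. Their setting excludes crossings, which
are present in every moduli space with $m\ge2$. To our knowledge no complete
expansion, and no continuation of the $\zeta$-function to $\C$, was known for
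these spaces, even on functions. For cones the corresponding results are due to
Cheeger \cite{Ch} and Br\"uning and Seeley \cite{BS}, and for general extensions
to \cite{KLP} and to Gil, Krainer and Mendoza \cite{GKM}.

We do not construct a parametrix. We use finite propagation speed, as in
\cite{CGT}, to write the trace as an integral of traces over boxes of size
$\sqrt t$. After rescaling, each of these is a \emph{smooth} function of the
coefficients of the metric, taken in the $L^\infty$ norm. This is an elementary
instance of the regular dependence of the Hodge--de Rham functional calculus on
the metric found in \cite{AKM}. The expansion of the metric then passes directly
to the trace. The last step is a simple case of the singular asymptotics lemma
\cite{BS}, or of the push-forward theorem \cite{Mel}.

The paper is organized as follows. Section \ref{s:statement} contains the
statements and some examples. Section \ref{s:formal} sets up the class of
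expansions, the facts we need about the metric, and the perturbation theory.
The model problems are treated in Section \ref{s:model}, and in Section
\ref{s:local} we reduce the trace to them. The main theorems are proved in
Section \ref{s:proofs}.

\section{Statement and examples of results}\label{s:statement}

\subsection{Statement of main result}
Let $\mathcal D_1,\mathcal D_2,\dots$ be the irreducible components of
$\Mb\setminus\M$. Each is a finite quotient of a product of smaller moduli
spaces and so has a Weil--Petersson volume; a point has volume $1$. Let $e_i$ be
the order of the isotropy group of $\Mb$ at a generic point of $\mathcal D_i$.
All volumes are those of the underlying spaces. Put
\[
V_\partial=\sum_i e_i^{1/3}\Vol(\mathcal D_i),\qquad
\kappa=\tfrac43\,\pi^{2/3}\,\Gamma(\tfrac23)\,\zeta_R(\tfrac43),\qquad
N_{p,q}=\binom mp\binom mq .
\]

\begin{theorem}\label{t:main}
Let $m=3g-3+n\ge1$ and $0\le p,q\le m$. Then $\Delta_{p,q}$ has discrete
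spectrum, and $\zeta(s,\Delta_{p,q})$ extends from $\Re s>m$ to a meromorphic
function on $\C$ whose poles lie in $m-\frac16\N_0$. In the half-plane
$\Re s>m-\frac56$ there are exactly two poles. Both are simple, and
\[
\Res_{s=m}\zeta(s,\Delta_{p,q})=\frac{N_{p,q}\Vol(\M)}{(4\pi)^m\,\Gamma(m)},\qquad
\Res_{s=m-\frac23}\zeta(s,\Delta_{p,q})
=\frac{N_{p,q}\,\kappa\,V_\partial}{(4\pi)^m\,\Gamma(m-\frac23)} .
\]
\end{theorem}

\begin{remark}
We can therefore define $-\log\det\Delta_{p,q}$ as the coefficient of $s$ in the
Laurent expansion of $\zeta(s,\Delta_{p,q})$ at $0$. The usual weighted
alternating sum over $q$ then defines the holomorphic torsion of $\M$ with
coefficients in $p$-forms. The remaining poles may be multiple. We do not decide
which of them occur, nor whether $s=0$ is one of them.
\end{remark}

\subsection{Examples}
Our volumes are $2^{-m}$ times the symplectic volumes, which are computed by
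Mirzakhani's recursion \cite{Mir}. So both residues are explicit.

\begin{example}
For $\M_{1,1}$ we have $\Vol(\M)=\pi^2/12$ and $V_\partial=1$. For $\M_{0,4}$ we
have $\Vol(\M)=\pi^2$ and $V_\partial=3$, which gives the formula of Section
\ref{ss:simple}.
\end{example}

\begin{example}
The first space of genus zero with crossings is $\M_{0,5}$. Its volume is
$\frac52\pi^4$. Its boundary consists of ten copies of $\Mb_{0,4}$, so
$V_\partial=10\pi^2$. On functions, $\zeta$ has residue $5\pi^2/32$ at $s=2$ and
residue $5\kappa/(8\,\Gamma(\frac43))$ at $s=\frac43$.
\end{example}

\subsection{The heat kernel expansion}
Theorem \ref{t:main} is a consequence of the following result.

\begin{theorem}\label{t:heat}
There are integers $l_a\ge0$ and constants $c_{al}$ such that, as $t\to0$,
\[
\Tr e^{-t\Delta_{p,q}}\sim\sum_{a=0}^\infty\sum_{l=0}^{l_a}
c_{al}\,t^{-m+a/6}(\log t)^l .
\]
The expansion begins
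\[
\Tr e^{-t\Delta_{p,q}}=\frac{N_{p,q}}{(4\pi t)^m}
\Big(\Vol(\M)+\kappa V_\partial\,t^{2/3}+O\big(t^{5/6}|\log t|^{l_5}\big)\Big).
\]
An expansion with the same powers holds for $\Tr F(\sqrt{t\Delta_{p,q}})$, for
every even Schwartz function $F$.
\end{theorem}

\section{Log-smooth metrics and Hilbert complexes}\label{s:formal}

\subsection{Log-smooth functions}
Put $\lambda_P(x)=(x,x\log x,\dots,x\log^Px)$. Let $F(x_1,\dots,x_N,z)$ take
values in a Banach space, where each $x_j$ ranges over a bounded interval
$(0,c]$ and $z$ over a compact set in a Euclidean space or a torus. We call $F$
\emph{log-smooth} if for every $M$ there are an integer $P$ and a $C^M$ map
$\Phi$ with
\[
F(x,z)=\Phi\big(\lambda_P(x_1),\dots,\lambda_P(x_N),z\big).
\]
The composite of $F$ with a smooth map defined near the closure of its range is
again log-smooth, with the same integers $P$.

Suppose that $F$ is polyhomogeneous conormal in $x$ and smooth in $z$, with
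expansions at $x_j=0$ in the terms $x_j^a\log^lx_j$, where $a\in\N_0$ and $l=0$
if $a=0$. Then $F$ is log-smooth. Indeed, each such term is a monomial in
$\lambda_P(x_j)$, and conormal remainders of high order are of class $C^M$.

\begin{lemma}\label{l:push}
Let $F(b,v_1,w_1,\dots,v_k,w_k)$ be a scalar log-smooth function, with
$v_j,w_j\in(0,1]$. Let $n_1,\dots,n_k$ be positive integers. Then, as $b\to0$,
\[
\int_{b^{n_1}}^1\!\!\cdots\!\int_{b^{n_k}}^1
F\Big(b,v_1,\frac{b^{n_1}}{v_1},\dots,v_k,\frac{b^{n_k}}{v_k}\Big)
\prod_j\frac{dv_j}{v_j}\ \sim\ \sum_{a\ge0}\sum_{l\le l_a}c_{al}\,b^a\log^lb .
\]
The bounds $l_a$ depend on $F$ only through the integers $P$.
\end{lemma}

\begin{proof}
Fix $N$ and take $M\ge(2k+1)N$. Apply Taylor's formula of order $N$ to $\Phi$ in
each of the $2k+1$ blocks of variables. This writes $F$ as a finite sum of terms
\[
R\cdot\prod_{x\in J}x^{a_x}\log^{l_x}x,\qquad
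a_x\le N-1,\qquad |R|\le C\prod_{x\notin J}x^{N-1/2}.
\]
Here $J$ is a subset of the variables, and $R$ depends only on the variables
outside $J$. If $b\notin J$, or if $v_j,w_j\notin J$ for some $j$, the term
contributes $O(b^{N-1})$, because $v_jw_j=b^{n_j}$.

Consider any other term. If $v_j,w_j\in J$, the $j$-th integral is elementary
and gives a polynomial in $b$ and $\log b$. If exactly one of $v_j,w_j$ lies
outside $J$, call it $x$ and use it as the variable of integration. The other
variable contributes $(b^{n_j}/x)^a\log^l(b^{n_j}/x)$ with $a\le N-1$. So the
integral converges on $(0,1]$, and extending it to this interval changes the
result by $O(b^{N-1})$. The extended integral is a polynomial in $b$ and
$\log b$.
\end{proof}

\subsection{The Weil--Petersson metric}
Near a stable curve with $k\ge0$ nodes we use plumbing coordinates
$(\tau_1,\dots,\tau_k,y)\in\C^k\times\C^{m-k}$, in which the $j$-th node is
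opened to $zw=\tau_j$; see \cite{ACG,Wo}. We choose the plumbing data
equivariantly. The finite local group $\Gamma$ then acts unitarily on $y$ and
permutes the $\tau_j$ up to roots of unity. Put
\[
r_j=(-\log|\tau_j|)^{-1/2},\qquad \theta_j=\arg\tau_j .
\]
Let $G(r,\theta,y)$ be the matrix of the metric in the real coframe
\begin{equation}\label{e:frame}
dr_j,\quad r_j^3\,d\theta_j,\quad \Re\,dy,\quad \Im\,dy .
\end{equation}
The form $r_j^3\,d\tau_j/\tau_j=2\,dr_j+ir_j^3\,d\theta_j$ has type $(1,0)$. So
the projection $\Pi$ onto $(p,q)$-forms is a constant matrix in this coframe.

We use the following theorem of Melrose and Zhu \cite{MZ}. They work with the
variables $r_j^2$; for the leading term (W2) see also \cite{Mas,Ya}.
\begin{enumerate}[(W1)]
\item $G$ is uniformly positive definite. It is polyhomogeneous conormal in
$(r_1,\dots,r_k)$ and smooth in $(\theta,y)$. Its expansion at $r_j=0$ consists of
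terms $r_j^a\log^lr_j$ with $a\in\N_0$, and $l=0$ if $a=0$.
\item At $r_j=0$, the matrix $G$ is that of the orthogonal sum of
$\pi^3(4\,dr_j^2+r_j^6d\theta_j^2)$ and the Weil--Petersson metric of the divisor
$\tau_j=0$.
\end{enumerate}
We also need to know that the metric is rotation invariant to infinite order
(compare \cite{MZ}). As this is essential for us, we include the argument.

\begin{lemma}\label{l:twist}
The matrix $\partial_{\theta_j}G$, and all its derivatives with respect to
$r_i\partial_{r_i}$, $\partial_{\theta_i}$ and $\partial_y$, are
$O(r_j^\infty)$.
\end{lemma}

\begin{proof}
By (W1) it is enough to show that the coefficients of the expansion at $r_j=0$
do not depend on $\theta_j$. For this we may fix $y$ and the values $\tau_i\ne0$,
$i\ne j$. Write $\tau=\tau_j$, $\tau'=e^{i\alpha}\tau$ and $L=-\log|\tau|$. We
show that the cometric changes by a positive power of $|\tau|$ when $\tau$ is
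replaced by $\tau'$.

Cutting the curves $C_\tau$ and $C_{\tau'}$ along $|z|=|\tau|^{1/2}$ gives the
same surface $C^\circ$. The covectors $d\tau/\tau$, $d\tau_i$, $dy$ are quadratic
differentials that depend holomorphically on $\tau$. On the neck they have the
form $\phi(z,w)(dz/z)^2$ with $\phi$ holomorphic. So on $C^\circ$ their values at
$\tau$ and $\tau'$ differ by $O(|\tau|^{1/2})$, measured on the neck against
$|dz/z|^2$. The cometric is the pairing $\int\phi_1\bar\phi_2/\varrho_\tau$,
where $\varrho_\tau$ is the hyperbolic metric. On the neck
$\varrho_\tau\ge cL^{-2}|dz/z|^2$; see \cite{Mas,Wo}. So it suffices to prove
\begin{equation}\label{e:rho}
\varrho_{\tau'}/\varrho_\tau=1+O(L^2|\tau|^{1/2})\quad\text{on }C^\circ .
\end{equation}

The neck $|\tau|<|z|<1$ lifts by a univalent map $\psi$ of degree one to the
annular cover of $C_\tau$, which we realize as a round annulus. Koebe's
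one-quarter theorem, applied to $\log\psi$ as a function of $\log z$, shows that
$z\psi'/\psi$ is bounded for $e|\tau|\le|z|\le1/e$. Its Laurent series has
constant term $1$. By Cauchy's estimates,
\[
\log\psi=\log z+\mathrm{const}+O(|\tau|^{1/2})
\]
on the band $|z|\asymp|\tau|^{1/2}$, with all derivatives in $\log z$. The
hyperbolic metric of the cover is rotation invariant. The logarithm of its
density with respect to $|d\psi/\psi|^2$ has bounded derivatives away from the
ends. Hence on the band the logarithm of the density of $\varrho_\tau$ is
rotation invariant up to $O(|\tau|^{1/2})$ in $C^2$.

We can therefore patch the two sides of $\varrho_\tau$ across the band in
$C_{\tau'}$ by a partition of unity. The result is a complete conformal metric on
$C_{\tau'}$ of curvature $-1+O(L^2|\tau|^{1/2})$. The Ahlfors--Yau Schwarz lemma
\cite{Yau}, applied in both directions, gives \eqref{e:rho}.
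\end{proof}

A smooth function of $(\tau,y)$ is smooth in $(r,\theta,y)$, has bounded
gradient, and satisfies the conclusion of Lemma \ref{l:twist}. This applies to
all our cutoff functions.

\subsection{Hilbert complexes}\label{ss:HC}
On any Riemannian manifold or orbifold, complete or not, we use the maximal de
Rham complex. Its domain consists of all $L^2$ forms $u$ with $du\in L^2$. It is
a Hilbert complex in the sense of \cite{BL}, so $D=d+d^*$ is self-adjoint. We
recall two standard facts.

First, the maximal complex of a Riemannian product is the tensor product of the
maximal complexes of the factors \cite{BL}. So $D^2$ is the sum of the operators
$D^2$ of the factors.

Second, multiplication by a bounded Lipschitz function $\psi$ preserves the
domains of $d$ and $d^*$, and $\|[D,\psi]\|\le\|d\psi\|_\infty$. By the usual
energy estimate, $e^{isD}$ has unit propagation speed. For $\eps>0$, let $\Pp$ be
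the Fr\'echet space of even Schwartz functions whose Fourier transform is
supported in $[-\eps,\eps]$. For $f\in\Pp$, the operator $f(hD)$ moves supports
by at most $\eps h$. Moreover, if an open subset $Q$ contains the
$2\eps h$-neighborhood of a set $E$, then
\begin{equation}\label{e:local}
f(hD)1_E=f(hD_Q)1_E .
\end{equation}

Now let $(H,d)$ be any Hilbert complex for which $D$ has discrete spectrum. Let
$R$ be the inverse of $d:(\ker d)^\perp\to\ran d$, extended by zero on
$(\ran d)^\perp$. Let $A$ be a bounded, positive, invertible operator that
preserves degrees. With the inner product $\langle A\cdot,\cdot\rangle$ we obtain
a new Hilbert complex, whose operator is $D_A=d+A^{-1}d^*A$. We write
$\|\cdot\|_\sigma$ for the Schatten norms.

\begin{lemma}\label{l:smooth}
Let $f$ be a Schwartz function, and suppose that $\|R\|_\sigma\le C_0$ for some
$1\le\sigma<\infty$. Then $A\mapsto f(D_A)$ is smooth from the operator norm to
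the trace norm. For $C_0^{-1}\le A\le C_0$ and all $l,N\ge0$, its $l$-th
derivative has norm at most
\[
C\big(\dim\ker D+\|R\|_\sigma^N\big),
\]
where $C$ depends only on $f,\sigma,C_0,l,N$. Also $\dim\ker D_A=\dim\ker D$, and
the ordered nonzero eigenvalues of $|D_A|$ and $|D|$ are comparable.
\end{lemma}

\begin{proof}
The closed subspaces $Z=\ker d$ and $B=\ran d$ do not depend on $A$. If $\iota$
is the inclusion of a closed subspace $V$, the $A$-orthogonal projection onto $V$
is $\pi_V=\iota(\iota^*A\iota)^{-1}\iota^*A$. It is smooth in $A$, with bounds
that do not depend on $V$, and so are $A^{\pm1/2}$.

Let $\pi_0$ be the projection onto $\ker D$. The analogues of $R$ and $\pi_0$ for
the new inner product are
\[
R_A=(1-\pi_Z)R\,\pi_B,\qquad \pi_A=(1-\pi_B)\pi_0\,\pi_Z .
\]
The first formula, used in both directions, gives the comparison of eigenvalues.
The kernels of $D$ and $D_A$ are both isomorphic to $Z/B$. The second formula
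shows that $\pi_A$ is smooth in trace norm, with derivatives $O(\dim\ker D)$.

The operator $R_A+A^{-1}R_A^*A$ inverts $D_A$ on the complement of its kernel and
vanishes on the kernel. Its conjugate $K$ by $A^{1/2}$ is self-adjoint for the
original inner product. It is smooth in $A$ for the norm $\|\cdot\|_\sigma$, and
it and its derivatives are $O(\|R\|_\sigma)$. We have
\[
f(D_A)=f(0)\pi_A+A^{-1/2}F(K)A^{1/2},\qquad F(x)=f(1/x),\quad F(0)=0 .
\]
The function $F$ is smooth and flat at $0$. So on a fixed interval containing the
spectrum of $K$ we can write $F(x)=x^NF_N(x)$ with $F_N\in C_c^\infty(\R)$. We
may assume $N\ge\sigma$. By H\"older's inequality $K^N$ is smooth in trace norm,
with derivatives $O(\|R\|_\sigma^N)$. By Duhamel's formula the $l$-th derivative
of $e^{isK}$ has operator norm $O((1+|s|)^l)$. So
$F_N(K)=\frac1{2\pi}\int\hat F_N(s)e^{isK}ds$ is smooth in operator norm, with
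bounded derivatives.
\end{proof}

\section{The model problems}\label{s:model}

\subsection{The horn}

\begin{lemma}\label{l:horn}
Give $(0,2)\times S^1$ the metric $dx^2+\delta^2x^6d\theta^2$, and decompose the
maximal complex into the Fourier modes $e^{i\nu\theta}$. On each mode, $D$ has
discrete spectrum, with at most $C(1+\lambda)$ eigenvalues in
$[-\lambda,\lambda]$, where $C$ is an absolute constant. If $\nu\ne0$ then
$|D|\ge|\nu|/8\delta$. Up to unitary equivalence, the zero mode does not depend
on $\delta$.
\end{lemma}

\begin{proof}
Contraction $\iota$ with $\partial_\theta$ has norm at most $8\delta$, and
$d\iota+\iota d=i\nu$ on the $\nu$-th mode. So for $\nu\ne0$ this mode is acyclic
and $\|R\|\le8\delta/|\nu|$. On the zero mode, rescaling $d\theta$ removes
$\delta$. The kernel there is finite dimensional, because it is defined by
ordinary differential equations.

The nonzero eigenvalues of $|D|$ are the singular values of $d$ on functions and
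of $d^*$ on $2$-forms, each counted twice. The Hodge star identifies the second
operator with a restriction of the first. In both cases the Rayleigh quotient is
at least $\int|u'|^2x^3dx\big/\int|u|^2x^3dx$. This is the quotient for radial
Neumann eigenfunctions on a ball in $\R^4$, so the min-max principle gives the
bound on the number of eigenvalues.
\end{proof}

\begin{proposition}\label{p:esa}
The operator $d+d^*$ on compactly supported smooth forms on $\M$ is essentially
self-adjoint.
\end{proposition}

\begin{proof}
First let $\Sigma$ be a compact surface with one tip, near which the metric is a
constant multiple of $dr^2+c^2r^6d\theta^2$. Near the tip, use orthonormal frames
and conjugate by $r^{3/2}$. On the $\nu$-th mode, $D$ becomes, up to a constant,
a direct sum of two systems on $L^2(dr)$:
\[
\begin{pmatrix}0&-\partial_r+V\\ \partial_r+V&0\end{pmatrix},\qquad
V=-\frac{3}{2r}\pm\frac{\nu}{cr^3}.
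\]
One of the two solutions $\exp(\pm\int V)$ is not square integrable at $0$. So
each system is in the limit point case, and $D$ is essentially self-adjoint on
$\Sigma$. The square of each system is $-\partial_r^2+V^2\mp V'$. For $\nu=0$ the
two potentials are $3/4r^2$ and $15/4r^2$. For $\nu\ne0$ they exceed
$r^{-2}+\nu^2/(2c^2r^6)$ when $r$ is small, uniformly in $\nu$. Hence, for
compactly supported $u$,
\begin{equation}\label{e:hardy}
\|\nabla u\|+\|u/r\|\le C(\|Du\|+\|u\|).
\end{equation}

Now consider the center of a plumbing chart. By (W2) there is a product metric
$g_0$ on $\Sigma^k\times(\text{flat torus})$ whose matrix in the coframe
\eqref{e:frame} is, near the corner, the constant value of $G$ at the center. Its
operator $D_0$ is essentially self-adjoint. It satisfies \eqref{e:hardy} with
each $r_j$ in place of $r$, since $\|D_0u\|^2$ is the sum of the corresponding
quantities for the factors.

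Using a cutoff function, interpolate between $g_0$ and the Weil--Petersson metric
in a small neighborhood of the center. By (W1) and Lemma \ref{l:twist}, the
matrices $G-G(\text{center})$ and $r_j\partial_{r_j}G$ are small there, while
$r_j^{-3}\partial_{\theta_j}G$ and $\partial_yG$ are bounded. So after identifying
orthonormal frames and volume forms, the operator $D_1$ of the new metric
satisfies
\[
|(D_1-D_0)u|\le\eta\Big(|\nabla u|+\sum_j|u|/r_j\Big)+C_\eta|u| .
\]
Here $\eta$ is as small as we like if the neighborhood is small. By the
Kato--Rellich theorem, $D_1$ is essentially self-adjoint. Thus every $u$
supported near the center with $u,Du\in L^2$ is a graph limit of compactly
supported smooth forms. Averaging over $\Gamma$ and using a partition of unity on
$\Mb$ completes the proof.
\end{proof}

In particular, the closure of this operator is the operator $D$ of the maximal
complex of $\M$.

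\subsection{The model boxes}\label{ss:boxes}
Let $I=(-\frac12,\frac12)$, and let $\{1,\dots,k\}=J_1\sqcup J_2\sqcup J_3$. The
\emph{model box} $Q$ is the product of a Euclidean factor $Q_y$ of dimension
$2(m-k)$ and of the following surfaces:
\[
\begin{array}{lll}
j\in J_1:& I\times I,& dx_j^2+dz_j^2,\\[2pt]
j\in J_2:& I\times S^1,& dx_j^2+\delta_j^2\,d\theta_j^2,\\[2pt]
j\in J_3:& (0,2)\times S^1,& dx_j^2+\delta_j^2x_j^6\,d\theta_j^2 .
\end{array}
\]
Here $0<\delta_j\le2$, and $Q_y$ is the product of a cube and a ball. Call the
product metric $g_\delta$.

Let $\gamma$ be a map of $Q$ that permutes the factors within each $J_i$, rotates
the circles, and acts orthogonally on the ball. We always take $\delta_j$
constant along the cycles of this permutation. Let $G$ be a bounded, uniformly
positive definite matrix function on $Q$, and let $\Psi$ be a bounded
endomorphism of the bundle of forms. We write both in the obvious orthonormal
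coframe of $g_\delta$, so that they range over subsets of $L^\infty$ spaces that
do not depend on $\delta$. Let $D_G$ be the operator of the maximal complex for
the metric with matrix $G$, and put
\[
T(G,\Psi,\delta)=\Tr\big(\gamma^*f(D_G)\Psi\big).
\]

\begin{proposition}\label{p:model}
Let $f$ be a Schwartz function. The following statements hold uniformly for
$C_0^{-1}\le G\le C_0$ and $|\Psi|\le C_0$.
\begin{enumerate}[(i)]
\item $T$ is smooth in $(G,\Psi)$. It and its derivatives are bounded uniformly
in $\delta$.
\item Restrict to $G$ and $\Psi$ that do not depend on $\theta_j$ for
$j\in J_2\cup J_3$. Then
\[
T=T'\big(G,\Psi,(\delta_j)_{j\in J_2}\big)
+O\big((\max_{j\in J_3}\delta_j)^\infty\big),
\]
where $T'$ is smooth in all its arguments up to and including $\delta_j=0$. If
$J_3$ is empty there is no error term.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the metric $g_\delta$. By Lemma \ref{l:horn} and the product formula,
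$D$ has at most $C(1+\lambda)^{2m}$ eigenvalues in $[-\lambda,\lambda]$, and its
nonzero eigenvalues are bounded away from $0$. Both bounds are uniform in
$\delta$. So $\|R\|_{2m+1}\le C$ and $\dim\ker D\le C$. The inner product defined
by $G$ is given by a multiplication operator that depends smoothly on
$G\in L^\infty$. Hence (i) follows from Lemma \ref{l:smooth}.

For (ii), let $S\subset J_2\cup J_3$. Let $H_S$ be the subcomplex spanned by the
Fourier modes with $\nu_j\ne0$ exactly for $j\in S$. The subcomplexes $H_S$ are
mutually orthogonal for $G$ and are preserved by $\Psi$. They are permuted by
$\gamma^*$. So $T=\sum_ST_S$, where $S$ runs over the unions of cycles and $T_S$
is the trace on $H_S$.

For $j\notin S$, rescaling $d\theta_j$ shows that $T_S$ does not depend on
$\delta_j$. In particular $T_\emptyset$ does not depend on $\delta$.

Let $S\ne\emptyset$, and put $\delta_S=\min_{j\in S}\delta_j$. Then $H_S$ is
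acyclic, and on it $\|R\|\le C\delta_S$. Therefore
\[
\|R\|_{4m+2}\le\|R\|^{1/2}\|R\|_{2m+1}^{1/2}\le C\delta_S^{1/2}.
\]
By Lemma \ref{l:smooth}, $T_S$ and all its derivatives in $(G,\Psi)$ are
$O(\delta_S^\infty)$. The terms for which $S$ meets $J_3$ give the error term.

It remains to differentiate in $\delta$. Multiplying the $\delta_j$ of one cycle
by a constant close to $1$ does not change the complex or the map $\gamma$. It
only changes the coframe by a constant diagonal matrix. So it has the same effect
on $T_S$ as a smooth linear change of $(G,\Psi)$ with $\delta$ fixed. It follows
that all derivatives of $T_S$ with respect to $\delta_j\partial_{\delta_j}$, $G$
and $\Psi$ are $O(\delta_S^\infty)$. Thus $T_S$ extends smoothly by zero to the
set $\delta_S=0$. We take $T'=\sum_{S\subset J_2}T_S$.
\end{proof}

\section{Reduction to the model problems}\label{s:local}

For $f\in\Pp$ and $h>0$ we study
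\[
\Theta_h(f)=\Tr\big(f(hD)\Pi\big)=\Tr f\big(h\sqrt{\Delta_{p,q}}\big).
\]
Throughout this section $b=h^{1/3}$ and $h$ is small. The number $\eps$ in the
definition of $\Pp$ will be chosen small, depending only on finitely many charts.

\subsection{Passing to a chart}
Choose a finite smooth partition of unity on $\Mb$ subordinate to plumbing
charts, and let $\varphi$ be one of its members. We may assume that its lift is
supported in $\{r_j<\frac12,\ |y|<1\}$. Using a $\Gamma$-invariant cutoff
function, interpolate between $G$ and the identity matrix away from
$\supp\varphi$. This gives a $\Gamma$-invariant metric on
\[
U=\big((0,2)\times S^1\big)^k\times\{|y|<2\}.
\]
Its matrix, still called $G$, is log-smooth and satisfies Lemma \ref{l:twist}.

This metric is quasi-isometric to a product of horns and a ball. By Lemmas
\ref{l:horn} and \ref{l:smooth}, $f(hD_U)$ has trace norm $O(h^{-2m})$. By
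\eqref{e:local}, $f(hD)\varphi$ is identified with the restriction of
$f(hD_U)\varphi$ to invariant forms. So $f(hD)$ has trace norm $O(h^{-2m})$.
Taking $f\ge0$ with $f(0)>0$, we conclude that $D$ has discrete spectrum and
\begin{equation}\label{e:weyl}
\#\{\text{eigenvalues of $D$ in }[-\lambda,\lambda]\}\le C(1+\lambda)^{2m}.
\end{equation}
Moreover,
\begin{equation}\label{e:gamma}
\Tr\big(f(hD)\varphi\Pi\big)=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\Theta^\gamma,
\qquad \Theta^\gamma=\Tr\big(\gamma^*f(hD_U)\varphi\Pi\big).
\end{equation}

Fix $\gamma$. Write $y=(y',y'')$, where $y'\in\C^{m'}$ is the component in the
fixed subspace of $\gamma$. The element $\gamma$ permutes the indices
$1,\dots,k$. Multiplying the $\tau_j$ by constant phases, we can arrange that on
each cycle $c=(j_1,\dots,j_l)$ it acts by
\[
(\tau_{j_1},\dots,\tau_{j_l})\mapsto
(\tau_{j_2},\dots,\tau_{j_l},e^{i\alpha_c}\tau_{j_1}),\qquad
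\alpha_c\in(-\pi,\pi].
\]

Only points that $\gamma$ moves very little contribute to $\Theta^\gamma$.
Indeed, suppose that $\dist(x,\gamma x)>3\eps h$ on a set $E$. Cut $E$ into
finitely many pieces $E'$ of diameter less than $\eps h$. For each piece we have
$1_{E'}\gamma^*f(hD_U)1_{E'}=0$. So $E$ contributes nothing to the trace.

\subsection{Windows}
Fix an even function $\beta\in C_c^\infty(-\frac18,\frac18)$ with $\int\beta=1$,
and put $B(x)=\int_{-\infty}^1\beta(x-u)\,du$. For each cycle $c$, let
$(r,\theta)$ be the coordinates belonging to its first index. On $\supp\varphi$
we have
\begin{align*}
1={}&\int_b^1\!\!\int_{S^1}\beta\Big(\frac{r-\rho}h\Big)
\beta\Big(\frac{\rho^3(\theta-\vartheta)}h\Big)\frac{\rho^3\,d\vartheta\,d\rho}{h^2}\\
&+\int_h^b\beta\Big(\frac{r-\rho}h\Big)\frac{d\rho}h\ +\ B\Big(\frac rh\Big).
\end{align*}
In the first term the circles are long compared with $h$. In the second they are
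short, but the distance to the divisor is still at least of order $h$. The third
term covers the tip. For the real coordinates of $y'$ we use
$1=\int\prod_i\beta((y'_i-\eta_i)/h)\,h^{-2m'}d\eta$, where $|\eta|\le\frac32$.

Multiply these identities together. Each resulting term assigns every cycle to
one of $J_1$, $J_2$, $J_3$, according to which of the three terms is chosen. It
is an integral of window functions $\chi$ with respect to the measure
\begin{equation}\label{e:mu}
d\mu=\frac{d\eta}{h^{2m'}}\prod_{c\subset J_1}
\frac{\rho_c^3\,d\rho_c\,d\vartheta_c}{h^2}\prod_{c\subset J_2}\frac{d\rho_c}h .
\end{equation}
To each window we attach an embedding of a model box $Q$ in $U$. We set
$y=(\eta,0)+h\tilde y$ with $\tilde y\in Q_y$, where the cube lies in the $y'$
directions and the ball in the $y''$ directions. For all $j$ in the cycle $c$ we
set
\begin{equation}\label{e:embed}
\begin{array}{lll}
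c\subset J_1:& r_j=\rho_c+hx_j,& \theta_j=\vartheta_c+hz_j/\rho_c^3,\\[2pt]
c\subset J_2:& r_j=\rho_c+hx_j,& \delta_j=\rho_c^3/h,\\[2pt]
c\subset J_3:& r_j=hx_j,& \delta_j=h^2 .
\end{array}
\end{equation}
In the last two cases $\theta_j$ is unchanged. The rescaled metric $h^{-2}g$ has
the matrix $\tilde G=WGW$ on $Q$. Here $W$ is diagonal, with the entry
$(r_j/\rho_c)^3$ in the angular slot of each $j\in J_1\cup J_2$ and all other
entries equal to $1$. So $C^{-1}\le\tilde G\le C$, uniformly in all parameters.

Let $x\in\supp\chi$ satisfy $\dist(x,\gamma x)\le3\eps h$. Then $|y''|\le C\eps h$,
and the $r_j$ of each cycle agree up to $C\eps h$. If $c\subset J_1$, the
$\theta_j$ of that cycle agree up to $C\eps h/\rho_c^3$, and
$|\alpha_c|\le C\eps h/\rho_c^3\le C\eps$. We choose $\eps$ so small that the
following hold.
\begin{enumerate}[(a)]
\item The last inequality forces $\alpha_c=0$. We may therefore discard all terms
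in which a cycle with $\alpha_c\ne0$ lies in $J_1$. In the remaining terms
$\gamma$ preserves $Q$ and acts on it as in Section \ref{ss:boxes}.
\item All such points $x$ lie in the set where $\chi'=1$. Here $\chi'$ is a fixed
cutoff function on $Q$ in the variables not restricted by $\chi$. Its support
stays away from the faces of $Q$ other than the tips.
\item $Q$ contains the $2\eps h$-neighborhood of $\supp\chi\chi'$.
\end{enumerate}
In the coordinates of $Q$, the function $\chi\chi'$ does not depend on any
parameter. Let $\tilde\Psi$ be the matrix of $\chi\chi'\varphi\Pi$ on $Q$.
Rescaling the metric by $h^{-2}$ replaces $D$ by $hD$, up to conjugation by a
constant in each degree. So (b), (c) and \eqref{e:local} give the exact formula
\begin{equation}\label{e:exact}
\Theta^\gamma=\sum_{J_1,J_2,J_3}\int T(\tilde G,\tilde\Psi,\delta)\,d\mu .
\end{equation}

\subsection{The full expansion}

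\begin{proposition}\label{p:full}
For $f\in\Pp$, as $h\to0$,
\[
\Theta_h(f)\sim\sum_{a\ge a_0}\sum_{l\le l_a}c_{al}(f)\,h^{-2m+a/3}\log^lh .
\]
The integers $a_0$ and $l_a$ do not depend on $f$.
\end{proposition}

\begin{proof}
Consider one term of \eqref{e:exact}. For $j\in J_2\cup J_3$ we have $r_j\le2b$
on $Q$. By Lemma \ref{l:twist}, averaging $\tilde G$ and $\tilde\Psi$ over these
$\theta_j$ changes them by $O(b^\infty)$ in $L^\infty$. Also $\delta_j=b^6$ for
$j\in J_3$, and $d\mu$ has total mass $O(h^{-2m})$. So by Proposition
\ref{p:model} we may replace $T$ by $T'$, evaluated on the averages, at the cost
of an error $O(b^\infty)$.

Introduce variables $v_c,w_c\in(0,1]$ by
\[
\begin{array}{llll}
c\subset J_1:& v_c=\rho_c,& w_c=b/\rho_c,& v_cw_c=b,\\[2pt]
c\subset J_2:& v_c=\rho_c/b,& w_c=h/\rho_c,& v_cw_c=b^2 .
\end{array}
\]
Then $y=(\eta,0)+b^3\tilde y$, and \eqref{e:embed} becomes
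\[
\begin{array}{lll}
c\subset J_1:& r_j=v_c(1+b^2w_cx_j),& \theta_j=\vartheta_c+w_c^3z_j,\\[2pt]
c\subset J_2:& r_j=bv_c(1+w_cx_j),& \delta_j=v_c^3,\\[2pt]
c\subset J_3:& r_j=b^3x_j .
\end{array}
\]
The nontrivial entries of $W$ are $(1+b^2w_cx_j)^3$ and $(1+w_cx_j)^3$.

We now regard $b$, $v_c$, $w_c$ as \emph{independent} variables, with $b$ small.
We claim that $\tilde G$ and $\tilde\Psi$ are log-smooth functions of
$(b,v,w;\vartheta,\eta)$ with values in $L^\infty(Q)$. In each case
$r_j=\xi u$, where $\xi$ is a nonconstant monomial in $(b,v)$. The factor $u$ is
either $x_j\in(0,2)$, or a function with values in $[\frac12,\frac32]$ that
depends polynomially on $(b,w)$. In both cases $u\log^lu$ is a smooth
$L^\infty(Q)$-valued function of the parameters. We have
\[
r_j\log^lr_j=\sum_{i=0}^l\binom li\,(\xi\log^i\xi)\,(u\log^{l-i}u),
\]
and $\xi\log^i\xi$ is a polynomial in $\lambda_P(b)$ and $\lambda_P(v_c)$ for
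$i\le P$. Finally, composition with a $C^{M+1}$ function is a $C^M$ map between
$L^\infty$ spaces. The claim thus follows from the log-smoothness of $G$ and
$\varphi$.

Averaging is a bounded linear map and $T'$ is smooth. So the integrand is a
scalar log-smooth function, and its integers $P$ do not depend on $f$. It remains
log-smooth after integration in $\vartheta$ and $\eta$. What is left of $d\mu$ is
a power of $b$ times
\[
\prod_{c\subset J_1}v_c^4\,\frac{dv_c}{v_c}\ \prod_{c\subset J_2}v_c\,\frac{dv_c}{v_c}.
\]
Lemma \ref{l:push} now gives the expansion of this term. Summing over the terms,
over $\gamma$ and over the charts completes the proof.
\end{proof}

\subsection{The first two terms}
Let $k_f(u)$ be the kernel of $f(\sqrt\Delta)$ on functions on $\R^{2m}$,
evaluated at two points at distance $u$. It vanishes for $u\ge\eps$.

\begin{proposition}\label{p:two}
For $f\in\Pp$, as $h\to0$,
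\begin{multline*}
\frac{h^{2m}}{N_{p,q}}\,\Theta_h(f)=k_f(0)\Vol(\M)\\
+\tfrac23(2\pi)^{2/3}\zeta_R(\tfrac43)\,V_\partial\,h^{4/3}
\int_0^\infty k_f(u)\,u^{1/3}du+o(h^{4/3}).
\end{multline*}
\end{proposition}

\begin{proof}
Note that $h^{4/3}=b^4$, and that $T$ is bounded. In \eqref{e:mu}, a cycle has
mass $O(h^{-2})$ in $J_1$, mass $O(h^{-2}b^4)$ in $J_2$, and mass $1$ in $J_3$.
So up to an error $O(h^{-2m}b^6)$ we need only consider the terms in which
$\gamma$ fixes $y$, all cycles have length one, $J_3$ is empty, and $J_2$ has at
most one element.

\smallskip
\emph{Terms with $J_2=\emptyset$.} Here $\gamma=1$ and $\chi'=1$. Put
$\rho=\min_j\rho_j$, or $\rho=1$ if $k=0$. By (W1) and Lemma \ref{l:twist}, Taylor
expansion at the center of $Q$ gives
\[
\tilde G=G_0+G_1+O(h^2/\rho^2),\qquad
\tilde\Psi=\chi\big(\Psi_0+\Psi_1+O(h^2/\rho^2)\big).
\]
Here $G_0$ and $\Psi_0$ are constant, while $G_1$ and $\Psi_1$ are linear on $Q$
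and of size $O(h/\rho)$. The reflection of $Q$ in its center preserves $G_0$ and
$\chi\Psi_0$, and it changes the signs of $G_1$ and $\chi\Psi_1$. So the first
variation of $T$ in the direction $(G_1,\chi\Psi_1)$ vanishes. By Proposition
\ref{p:model}(i) and \eqref{e:local},
\[
T=N_{p,q}\,k_f(0)\,\varphi\sqrt{\det G}+O(h^2/\rho^2),
\]
where $\varphi$ and $G$ are evaluated at the center. The error integrates to
$O(h^{2-2m})$. So these terms contribute
\begin{equation}\label{e:bulk}
h^{-2m}N_{p,q}\,k_f(0)\int_{\{\text{all }r_j\ge b\}}\varphi\,d\mathrm{vol}
+O(h^{2-2m}).
\end{equation}

\smallskip
\emph{Terms with $J_2=\{j\}$.} Here $\gamma$ fixes the divisor $\tau_j=0$
pointwise and rotates $\tau_j$ by an angle $\alpha$. Such elements form a cyclic
group, whose order $e$ is the isotropy order of this divisor. With $v=\rho_j/b$,
the $j$-th factor of $d\mu$ is $h^{-2}b^4\,dv$.

Fix $v$ and the other parameters, and let $h\to0$. Then $\tilde G$ converges in
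$L^\infty$ to the constant value of $G$ at $r_j=0$. By (W2) the limit metric is
that of a flat cylinder, whose circle has length
\[
\ell=2\pi^{5/2}v^3=\frac{\hat r^3}{4\pi^2},\qquad\text{where }\hat r=2\pi^{3/2}v .
\]
On a flat cylinder the kernel is a sum over images, and rotations act trivially
on the parallel coframe. By dominated convergence, and after summing over the $e$
elements $\gamma$, these terms contribute $h^{-2m}b^4N_{p,q}$ times
\[
\int_{\tau_j=0}\varphi\,d\mathrm{vol}\cdot
\int_0^{2\pi^{3/2}}\ell\sum_{i\in\Z}k_f\big(|i|\ell/e\big)\,d\hat r\ +\ o(1).
\]
The summands with $i=0$ supply, up to $o(b^4)$, the integrals over the sets
$\{r_j<b\}$ that are missing in \eqref{e:bulk}. For $i\ne0$ we may extend the
integral to $\hat r=\infty$, since $\eps$ is small. Using
$d\hat r=\frac13(2\pi)^{2/3}\ell^{-2/3}d\ell$, we find
\[
\int_0^\infty\ell\sum_{i\ne0}k_f\big(|i|\ell/e\big)\,d\hat r
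=\tfrac23(2\pi)^{2/3}e^{4/3}\zeta_R(\tfrac43)\int_0^\infty k_f(u)\,u^{1/3}du .
\]

A generic point of $\mathcal D_i$ has $|\Gamma|/e_i$ preimages in the chart. So
the division by $|\Gamma|$ in \eqref{e:gamma} turns $e^{4/3}$ into $e_i^{1/3}$.
Summing over the partition of unity gives the result.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{The heat expansion: Theorem \ref{t:heat}}
By Proposition \ref{p:two} we may take $a_0=0$ in Proposition \ref{p:full}, and
the only terms with $a\le4$ are the two computed there. By \eqref{e:weyl}, each
$\Theta_h$ is a continuous linear functional on the Schwartz space, and the
family $(\Theta_h)_{h\ge c}$ is equicontinuous for every $c>0$.

The coefficients $c_{al}$ are obtained one after another as pointwise limits of
continuous functionals on $\Pp$. By the Banach--Steinhaus theorem they are
continuous. By the same theorem, for each $N$ there is a Schwartz seminorm
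$\|\cdot\|_{(N)}$ such that
\begin{equation}\label{e:unif}
\Big|\Theta_h(f)-\sum_{a\le N}\sum_{l\le l_a}c_{al}(f)h^{-2m+a/3}\log^lh\Big|
\le\|f\|_{(N)}\,h^{-2m+N/3}
\end{equation}
for all $f\in\Pp$ and $0<h\le1$.

Let $F$ be an even Schwartz function. A dyadic partition of its Fourier transform
gives
\[
F(x)=\sum_{j\ge0}f_j(2^jx),\qquad f_j\in\Pp,
\]
where every Schwartz seminorm of $f_j$ is $O(2^{-Kj})$ for every $K$. Then
$\Theta_h(F)=\sum_j\Theta_{2^jh}(f_j)$. Apply \eqref{e:unif} to the terms with
$2^jh\le1$. The errors add up to $O(h^{-2m+N/3})$. The terms with $2^jh>1$ add up
to $O(h^\infty)$, and so do the corresponding finite sums in \eqref{e:unif}.
Writing $\log(2^jh)=j\log2+\log h$ and summing over all $j$, we obtain an
expansion of $\Theta_h(F)$ in the same terms $h^{-2m+a/3}\log^lh$.

The kernel belonging to $f(\lambda\,\cdot)$ is $\lambda^{-2m}k_f(u/\lambda)$. So
the formula of Proposition \ref{p:two} is compatible with dilations. It is also
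continuous in the Schwartz topology. Hence it holds for $F$.

Finally take $F(x)=e^{-x^2}$ and $h=\sqrt t$. Then
$k_F(u)=(4\pi)^{-m}e^{-u^2/4}$, and
\[
\tfrac23(2\pi)^{2/3}\zeta_R(\tfrac43)\int_0^\infty e^{-u^2/4}u^{1/3}du
=\tfrac13(8\pi)^{2/3}\,\Gamma(\tfrac23)\,\zeta_R(\tfrac43)=\kappa .
\]
This proves Theorem \ref{t:heat}. \qed

\subsection{The $\zeta$-function: Theorem \ref{t:main}}
By \eqref{e:weyl} the spectrum is discrete, and for $\Re s>m$,
\[
\Gamma(s)\,\zeta(s,\Delta_{p,q})=\int_0^\infty t^{s-1}
\big(\Tr e^{-t\Delta_{p,q}}-\dim\ker\Delta_{p,q}\big)\,dt .
\]
The integral over $t\ge1$ is entire. On $(0,1)$ we insert the expansion of
Theorem \ref{t:heat} and use
\[
\int_0^1t^{s-1-m+a/6}(\log t)^l\,dt=\frac{(-1)^l\,l!}{(s-m+a/6)^{l+1}} .
\]
The remainders are holomorphic in half-planes that exhaust $\C$, and the kernel
contributes a multiple of $1/s$. So $\zeta(s,\Delta_{p,q})$ is meromorphic on
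$\C$, with poles in $m-\frac16\N_0$. In $\Re s>m-\frac56$ only the first two
terms of the expansion produce poles. They give the stated residues, which are
positive. \qed

\end{document}
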